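# Negative and maximal log Kodaira dimension are symplectic invariants of affine varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that having log Kodaira dimension $-\infty$, and being of log general type, are symplectic invariants of smooth affine varieties in every dimension. The main step is a logarithmic Kollár–Ruan theorem for rational curves with one or two punctures. We also determine which weighted homogeneous Milnor fibres contain exact Lagrangian tori.

## 1. Introduction

Let $U$ be a smooth connected complex affine variety of dimension $n\ge1$. Intersecting it with a large ball gives a Liouville domain $\overline U$, with completion $\widehat U$. For a compactification $X$ with simple normal crossing (SNC) boundary $D$, the log Kodaira dimension is $\bar\kappa(U)=\kappa(X,K_X+D)$. McLean [M] asked to what extent $\bar\kappa$ is a symplectic invariant.

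Write $V\preceq U$ if $\dim V=\dim U$ and $\overline V$ has an exact symplectic embedding in $\widehat U$. Symplectomorphic varieties satisfy $V\preceq U\preceq V$ [M, §2].

Following [M], call $U$ *$k$-uniruled* if every point lies on the image of a nonconstant morphism from $\mathbb P^1$ minus at most $k$ points. Call a Liouville domain $(M,\theta)$ *$(k,\Lambda)$-uniruled* if the following holds. For every convex compatible $J$, and every interior point near which $J$ is integrable, there is a proper genus zero $J$-holomorphic curve in $\operatorname{int}M$ through that point, with $b_1\le k-1$ and area at most $\Lambda$. Convex means that $\theta\circ J=d\phi$ near $\partial M$, where $\partial M$ is the regular maximal level set of $\phi$.

### Previous results

Kollár and Ruan proved that uniruledness of smooth projective varieties is a symplectic invariant. In the affine case, McLean proved:

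- **(M1)** If $\overline U$ is $(k,\Lambda)$-uniruled, then $U$ is $k$-uniruled [M, Theorem 3.3].
- **(M2)** If $U$ is 1-uniruled, then $\bar\kappa(U)=-\infty$. If it is 2-uniruled, then $\bar\kappa(U)<n$ [M, §6].

He obtained a converse to (M1) under a stronger hypothesis, "compactified $k$-uniruledness". He deduced that $\bar\kappa$ is invariant for acyclic surfaces. He also showed that a threefold with $\bar\kappa=2$, whose boundary is nef and linearly equivalent to a smooth divisor, is not symplectomorphic to one of log general type.

Zhou [Z] showed that a $k$-dilation in symplectic cohomology forces $\bar\kappa=-\infty$. Li and Ning [LN] studied a symplectic analogue of $\bar\kappa=-\infty$ in real dimension four. I know of no earlier proof that either $\bar\kappa=-\infty$ or $\bar\kappa=n$ is invariant in general.

### New results

**Theorem A.** Suppose $V\preceq U$.

1. If $\bar\kappa(U)=-\infty$, then $\bar\kappa(V)=-\infty$.
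2. If $\bar\kappa(U)<n$, then $\bar\kappa(V)<n$.

In particular, each of the conditions $\bar\kappa=-\infty$, $0\le\bar\kappa<n$ and $\bar\kappa=n$ is a symplectic invariant.

**Theorem B.** Let $k\in\{1,2\}$. If $U$ is $k$-uniruled, then every $2n$-dimensional Liouville domain exactly embedded in $\widehat U$ is $(k,\Lambda)$-uniruled for some $\Lambda$. Thus the converse of (M1) holds for these $k$.

**Theorem C.** Both implications in (M2) are equivalences.

**Corollary D.** If $\bar\kappa(U)=-\infty$, then $\widehat U$ contains no exact Lagrangian torus. Moreover, let $f(z_0,\dots,z_n)$, $n\ge2$, be weighted homogeneous of degree $\alpha$ for positive integer weights $\alpha_i$, with an isolated critical point. Then the Milnor fibre $\{f=1\}$ contains an exact Lagrangian torus if and only if $\sum\alpha_i\le\alpha$.

For $f=\sum z_i^{b_i}$ the condition is $\sum 1/b_i\le1$. The criterion was known for $n=2$ by Ritter [R] and Keating [Ke]. Nonexistence was known for several families in higher dimensions [L, Z], and is predicted by [L, Conjecture 5.2].

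The first half of Theorem C also follows from the logarithmic bend-and-break of Chen and Tseng [CT], combined with [BCHM, BDPP]. We give a short direct proof. The second half, and hence Theorem A(2), uses the following result from a recent preprint.

**Xu's theorem** [X, Theorem 1.1]. *The smooth locus of a klt Fano variety contains a free rational curve.*

Theorem A(1), Theorem B and Corollary D use only published results. We do not distinguish the values $0,\dots,n-1$ of $\bar\kappa$ from one another.

### Method

Our counting method resembles that of El Alami [EA, §3]. He counts discs with full tangency to a divisor by writing them as Blaschke products, and compactifies by letting the degree drop. He keeps all perturbations away from the divisor, and reads off the count as the degree of a proper map.

We count spheres with full tangency to $D$, also as a degree. The equation stays integrable near the poles, so the locus where the degree drops has real codimension two, and no virtual cycles are needed. We then compute the degree modulo a large prime, as in Smith theory. The use of minimal curves comes from Kollár and Ruan. The tori in Corollary D come from El Alami's "nearly degenerate" hypersurfaces.

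## 2. Algebraic curves

By resolution of singularities, embed $U\subset\mathbb C^N$ as a closed subvariety whose closure $X\subset\mathbb P^N$ is smooth, with SNC boundary $D=\sum D_i$. The hyperplane at infinity cuts out $H=\sum m_iD_i$, with all $m_i>0$.

The order of a pole of a map to $\mathbb C^N$ is the largest order among its coordinates. Let $U_{k,d}$ be the constructible set of values $u(\infty)\in U$ of nonconstant rational maps $u:\mathbb P^1\dashrightarrow U$ with at most $k$ poles, of total order at most $d$.

We write such maps as
$$u(w)=u(\infty)+R(w)/q(w),\qquad q\text{ monic},\quad \deg R<\deg q.$$
Replacing $u(w)$ by $u(w/t)$ multiplies the roots of $q$ by $t$, and the coefficient of $w^i$ in $R$ by $t^{\deg q-i}$. All these weights are positive. A *cone* is a closed algebraic set invariant under this scaling.

Say that a sequence of meromorphic maps is *nearly in $U$* if the Euclidean distance from their finite values to $U$ tends uniformly to zero.

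**Lemma 1.** Let $u_j$ be nearly in $U$, each with between $1$ and $k$ poles, of total order at most $d$. Then $x\in U_{k,d}$ in either of the following cases.

(a) The $u_j$ are rational and $u_j(\infty)\to x$.

(b) The $u_j$ are defined on a closed disc, their poles tend to its centre, and $u_j\to x$ uniformly on its boundary.

*Proof.* First, (a) for $k$ implies (b) for $k$. Let $r_j$ be the sum of the principal parts of $u_j$. By Cauchy's formula, $u_j-r_j\to x$ uniformly on a smaller concentric disc. Clearing denominators and applying the maximum principle shows that $u_j\to x$ on the boundary of that disc. Hence $r_j\to0$ uniformly outside it. So $x+r_j$ is nearly in $U$, and (a) applies.

Now we prove (a) by induction on $k$. Translate so that $0$ is a pole of $u_j$. Scale so that the vector formed by the roots of $q_j$ and the coefficients of $R_j$ has norm one, and pass to a limit $(q,R)$. If $R\ne0$, then $x+R/q$ is the required map. Otherwise $q$ vanishes at $0$ and at some other point. Then $k\ge2$, and (b) for $k-1$ applies to a small disc about $0$. ∎

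Thus $U_{k,d}$ is Zariski closed. Since $\mathbb C$ is uncountable, $U$ is $k$-uniruled exactly when $U_{k,d}=U$ for some $d$.

### Proof of Theorem C

For a general hyperplane section $H'$ and small rational $\epsilon>0$, put $\Theta=D-\epsilon H+\epsilon H'$. Then $\Theta\sim_{\mathbb Q}D$ is big and $(X,\Theta)$ is klt. By [BCHM, Theorem 1.2 and Corollary 3.9.2], if $K_X+D$ is pseudoeffective, it becomes semiample on a minimal model. In particular $\bar\kappa(U)\ge0$ in that case.

**The case $\bar\kappa(U)=-\infty$.** Now $K_X+D$ is not pseudoeffective. By [BDPP, Theorem 0.2], a general $x\in U$ lies on a member $f:C\to X$ of a covering family with $e=-(K_X+D)\cdot C>0$. Take $C$ smooth, of genus $\gamma$. Put $h=H\cdot C$ and $d_0=\lceil4nh/e\rceil$.

It suffices to show that all but finitely many points of $f^{-1}(U)$ map into $U_{1,d_0}$, since this set is closed. The condition on points is constructible. As in Mori's argument, we may therefore spread out and prove the claim over $\overline{\mathbb F}_p$.

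Precompose $f$ with a Frobenius morphism of large degree $r$. Choose any $b=\lfloor re/2n\rfloor$ distinct points $c_i$ mapping to $U$. Deformations fixing their images have dimension at least $-rK_X\cdot C+n(1-\gamma)-nb$ [Ko, II.1.7]. Fixing the pullback of every $D_i$ imposes at most $rD\cdot C$ equations. This leaves dimension at least $re+n(1-\gamma)-nb>0$.

The resulting maps have the same polar divisor, so they form a positive-dimensional constructible set of $N$-tuples of sections of a line bundle of degree $rh$. This set has a Laurent series point
$$f_t=t^{-\beta}(s+O(t)),\qquad \beta>0,\quad s\ne0.$$
Since $f_t(c_i)$ is constant, $s$ vanishes at each $c_i$. At some $c_i$ its order $j_0$ is at most $rh/b\le d_0$.

Expand $f_t=f(c_i)+\sum_{j\ge1}A_j(t)z^j$ at that point. We have $\operatorname{val}A_j\ge-\beta$, with equality for $j=j_0$. So $\sigma=\max_j(-\operatorname{val}A_j/j)$ is attained only for $j\le j_0$. Substituting $z=t^\sigma\zeta$ and setting $t=0$ gives a nonconstant polynomial curve in $U$ through $f(c_i)$, of degree at most $d_0$. The $c_i$ were arbitrary, so fewer than $b$ points fail the claim.

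**The case $0\le\bar\kappa(U)<n$.** On a $\mathbb Q$-factorial klt minimal model, $K_{X'}+D'$ is pulled back by a fibration $X'\to Y$ with $\dim Y<n$. Since $D'$ is big, $K_{X'}$ is not pseudoeffective over $Y$. By [BCHM, Corollary 1.3.3], there is a birational contraction over $Y$ to a Mori fibre space $X''$. Its general fibre is a klt Fano variety on which $K_{X''}+D''$ is numerically trivial.

Xu's theorem gives a free rational curve in the smooth locus of that fibre. It is also free in $X''$. A general deformation avoids any given subset of codimension two [Ko, II.3.7], so it lies where $X''\dashrightarrow X$ is an open immersion. We obtain a free curve $f$ in $X$ with
$$l:=-K_X\cdot f=D\cdot f.$$

Put $d=H\cdot f$. For general $x$, the deformations of $f$ sending $\infty$ to $x$ form a family of dimension $l$. Order the $l$ points of the pullbacks of the $D_i$, counted with multiplicity, and take a closure. This gives an irreducible $l$-dimensional cone $Z$ of tuples $(a_1,\dots,a_l,R)$ such that
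$$x+R\Big/\prod(w-a_i)^{d_i}$$
maps into $U$. Here $d_i>0$, $\sum d_i=d$, and $R$ does not vanish identically on $Z$.

Suppose $x\notin U_{2,d}$, and take a cone with these properties with $l$ minimal. Then $l\ge3$. The fibre of $Z\to\mathbb C^l$ over $0$ is the origin alone. As the weights are positive, this map is finite and hence surjective.

A component of $Z\cap\{a_1=a_2\}$ has dimension $l-1$, so it maps onto that hyperplane. By minimality of $l$, $R$ vanishes on it. Thus $Z$ contains a point with $R=0$ at which $a_1=a_2$ is the only coincidence among the $a_i$. This point is a limit of nonconstant maps. Lemma 1(b), applied near one of the $a_i$, gives $x\in U_{2,d}$, a contradiction. Hence $U_{2,d}=U$. ∎

## 3. The cone of minimal curves

In Sections 3–6, $k\in\{1,2\}$ is the least integer for which $U$ is $k$-uniruled, and $d$ is least with $U_{k,d}=U$.

If $k=1$, put $a=0$ and $q_a=w^d$. If $k=2$, put $q_a=(w-a)^{d_+}(w+a)^{d_-}$, where $d_\pm\ge1$ and $d_++d_-=d$. Call a map $P/q_a$ *full* if it has exactly $k$ poles, of total order $d$. In a family of full maps into $U$, the contact orders with the $D_i$ are locally constant.

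Write $T^{\log}=T_X(-\log D)$. The *log degree* of a sphere $u$ is $\deg u^*T^{\log}$.

Choose $x\in U$ such that:

1. $x\notin U_{k,d-1}$, and $x\notin U_{1,d}$ if $k=2$;
2. $u^*T^{\log}$ is globally generated for every full rational map $u$ with $u(\infty)=x$.

A general point satisfies (2). Indeed, scale to $a=1$ when $k=2$, and stratify the spaces of full maps into finitely many smooth varieties. Their tangent vectors are sections of $u^*T^{\log}$, because the contact points and orders are fixed. If $x$ is a regular value of evaluation at $\infty$ on every stratum, these sections span the fibre at $\infty$. On $\mathbb P^1$ this implies global generation.

Fix the pole orders and the log degree $e$ of one full map through $x$. Let $W$ be the vector space of pairs $(a,R)$ with $\deg R<d$. Let $Z\subset W$ consist of $0$ and the pairs for which $x+R/q_a$ is a full map into $U$ of log degree $e$.

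The set $Z$ is closed, and so is a cone. To see this, note that a limit which is not full has $R=0$ by (1). It then has $a=0$ by (1) and Lemma 1(b).

By (2), $H^1(u^*T^{\log}(-1))=0$ along $Z\setminus\{0\}$. Hence $Z$ has pure dimension $m=e+k-1$, and $m\ge1$ by scaling. If $k=2$, the function $a$ vanishes on $Z$ only at $0$, which forces $m=1$ and $e=0$.

By graded Noether normalization, choose weighted homogeneous polynomials
$$g=(g_1,\dots,g_m):W\to\mathbb C^m,\qquad Z\cap g^{-1}(0)=\{0\}.$$
Take $g=a$ when $k=2$. Let $\mu>0$ be the degree of the finite map $g|_Z$.

Let $J_0$ be the complex structure of $X$, and put
$$\rho=\tfrac12\log(1+|z|^2),\qquad \lambda=-d\rho\circ J_0,\qquad\omega=d\lambda.$$
Then $\omega$ is the Fubini–Study form, and a sphere of degree $d$ has area $E=2\pi d$. A *$J$-curve* will mean a nonconstant $J$-holomorphic map to $U$ of area at most $E$, with domain $\mathbb C$ if $k=1$ and $\mathbb C^*$ if $k=2$. A nonconstant plane of area at most $E$ through a point gives a $J$-curve through it in either case.

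**Theorem 2.** Let $J$ be an $\omega$-tame almost complex structure on $U$, equal to $J_0$ near $x$ and outside a compact set. Then a $J$-curve passes through $x$.

We assume that no $J$-curve passes through $x$, and derive a contradiction. Fix a closed holomorphic coordinate ball $B$ centred at $x$, near which $J=J_0$. Fix $\rho_0$ such that $B\subset\{\rho<\rho_0\}$ and $J=J_0$ on $\{\rho\ge\rho_0\}$.

## 4. Compactness

**Lemma 3.** Let $u_j:\Omega_j\to U$ have area at most $E$, where the $\Omega_j$ exhaust a connected Riemann surface $\Omega$. Suppose they are holomorphic for domain-dependent tame structures, all equal to $J_0$ on $\{\rho\ge\rho_0\}$, which converge smoothly to a tame family $(J_w)$.

(a) If the $u_j$ map a fixed nonempty open set into a fixed compact subset of $U$, then a subsequence converges in $C^\infty_{\rm loc}$ to a map $\Omega\to U$.

(b) If $u_j(w_0)\to y\in U$, then either the same conclusion holds, or there is a nonconstant $J_{w_0}$-holomorphic plane in $U$ through $y$, of area at most $E$.

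*Proof.* (a) By convergence modulo bubbling [MS, §4.6], a subsequence converges off a finite set to a pseudoholomorphic map $u:\Omega\to X$. Its image is not contained in $D$. The structures are integrable near $D$, so $u^{-1}(D)$ is discrete.

Thus every point is surrounded by a small circle on which the $\rho\circ u_j$ are uniformly bounded. These functions are subharmonic where they exceed $\rho_0$, so they are also uniformly bounded inside. Any bubble would therefore lie in $U$, which is impossible because $\omega|_U$ is exact.

(b) Fix a small closed ball about $y$. Let $r_j$ be the largest radius of a coordinate disc about $w_0$ that $u_j$ maps into it. If $r_j\not\to0$, use (a). Otherwise apply (a) to $u_j(w_0+r_jz)$. The limit sends $0$ to $y$ and meets the boundary of the ball. ∎

**Lemma 4.** If $k=2$, we can shrink $B$ so that no $J$-curve meets it.

*Proof.* Otherwise there are $J$-curves $c_j:\mathbb R\times S^1\to U$ with $c_j(0,0)\to x$. By Lemma 3(b) and our assumption, a subsequence converges locally to the constant $x$.

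Each $c_j$ leaves $B$, by Liouville's theorem. Choose $s_j$ of least absolute value such that $c_j(\{s_j\}\times S^1)$ meets $\partial B$. After reversing the cylinders if necessary, $s_j\to+\infty$. By Lemma 3(a), the translates by $s_j$ subconverge to a cylinder $c$ that meets $\partial B$ and maps $(-\infty,0]\times S^1$ into $B$.

The mean of a holomorphic function over the circles of a cylinder is constant. So in the coordinates of $B$, the mean of $c$ over each circle with $s\le0$ is $x$. Hence $c$ extends over $-\infty$ with value $x$. This is a nonconstant plane through $x$, a contradiction. ∎

## 5. Moduli spaces

We use three settings. In each, $\Delta\subset\mathbb C$ contains the poles in its interior.

- **(I)** $k=1$ and $\Delta=\{|w|\le1/2\}$.
- **(II)** $k=2$, $\Delta=\{|w|\le1/2\}$, and $a$ varies in $\{|a|<1/4\}$.
- **(III)** $k=2$, $a\ne0$ is fixed, and $\Delta$ consists of two small disjoint closed discs around $\pm a$.

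Put $\Gamma=\partial\Delta$ and $\Sigma=\mathbb P^1\setminus\operatorname{int}\Delta$. A smooth family $\mathbf J=(J_w)_{w\in\mathbb P^1}$ of tame structures is *admissible* if
$$J_\infty=J,\qquad J_w=J_0\text{ for }w\in\Delta,\qquad J_w=J_0\text{ on }\{\rho\ge\rho_0\}.$$
Admissible families form a nonempty connected space, since the space of tame structures on a vector space is contractible.

### 5.1 The Fredholm problem

Let $\mathcal H$ be the Banach algebra of holomorphic functions on $\Delta$ of class $W^{1,4}$. Let $\mathcal A$ be the set of pairs $(a,P)$, with $P\in\mathcal H^N$, such that $P/q_a$ maps into $U$ away from its poles. Let $\mathcal A^\circ$ be the open subset of full maps.

The set $\mathcal A^\circ$ is a complex Banach submanifold. Indeed, holomorphic discs in $X$ form a Banach manifold on which interior jet evaluation is a submersion. Prescribed contact orders with an SNC divisor define a submanifold of the jet space. At fixed $a$, the tangent space of $\mathcal A^\circ$ consists of the holomorphic sections of $u^*T^{\log}$ over $\Delta$.

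For a submanifold $S\subset\mathcal A$, let $\mathcal B(S)$ consist of an element $(a,P)\in S$ together with a $W^{1,4}$ map $\Sigma\to U$ that agrees with $P/q_a$ on $\Gamma$. This is a Banach manifold, because restriction from $\Sigma$ to $\Gamma$ is a split submersion. We write its elements as $(a,u)$, with $u$ defined on $\mathbb P^1$, and regard $\bar\partial_{\mathbf J}u$ as an $L^4$ form on $\Sigma$. Its zeros are smooth spheres in $X$ of area at most $E$. A zero without poles is constant.

Define
$$\mathcal M(\mathbf J)=\{(a,u)\in\mathcal B(\mathcal A^\circ):\ \bar\partial_{\mathbf J}u=0,\ \deg u^*T^{\log}=e,\ u(\infty)=x\}.$$
Since $\bar\partial$ is surjective over $\Delta$, the linearization at fixed $a$ has the kernel and cokernel of a real Cauchy–Riemann operator on $u^*T^{\log}\to\mathbb P^1$. So the expected real dimension of $\mathcal M(\mathbf J)$ is $2m$ in (I) and (II), and $0$ in (III).

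We use the canonical orientation of such operators [MS, §3.2], together with the complex orientation of the $a$-plane. It is independent of $\Delta$ and invariant under holomorphic reparametrization. For integrable solutions it is the complex orientation.

### 5.2 The boundary has codimension two

The product decomposition in the next proof is an analytic version of the Grinberg–Kazhdan–Drinfeld theorem on arc spaces [D].

**Lemma 5.** In each setting there are countably many complex submanifolds $S\subset\mathcal A\setminus\mathcal A^\circ$, called *strata*, with the following properties. They do not depend on $\mathbf J$, and $\bar\partial_{\mathbf J}$ is Fredholm on each $\mathcal B(S)$. Suppose elements of $\mathcal B(\mathcal A^\circ)$ of index $I$ converge to a map that is not full and is smooth on $\Gamma$. Then the limit lies in some $\mathcal B(S)$, and has index at most $I-2$ there.

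*Proof.* **Local equations.** Take $y_0=(a_0,P_0)\in\mathcal A$ with $u_0=P_0/q_{a_0}$ smooth on $\Gamma$. Choose linear coordinates $(z',z'')\in\mathbb C^n\times\mathbb C^{N-n}$, and an $(N-n)$-tuple $F$ of polynomials vanishing on $U$, such that
$$\delta=\det(\partial F/\partial z'')$$
has no zero on $u_0(\Gamma)$. Generic coordinates and generic combinations of generators of the ideal will do, since failure at a point has real codimension two and $\dim\Gamma=1$.

Near $u_0(\Gamma)$ we then have $U=\{F=0\}$, and $z'$ gives local coordinates on $U$. For large $L$, the map $\Phi(a,P)=q_a^LF(P/q_a)$ is polynomial. By analytic continuation from $\Gamma$, we have $\mathcal A=\Phi^{-1}(0)$ near $y_0$.

**A product decomposition.** Cramer's rule gives polynomial vector fields $V_1,\dots,V_n$ that annihilate $F$ and have $z'$-components $\delta\,\partial/\partial z_i'$. Take $L$ larger than their degrees. For small $h\in\mathcal H^n$, let $\Psi(\cdot,h)$ be the time-one flow of
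$$\dot a=0,\qquad\dot P=q_a^L\sum_i h_iV_i(P/q_a).$$
The right side is polynomial and divisible by $q_a$. So the flow preserves $\Phi$, $a$ and $P\bmod q_a$. In particular it preserves fullness.

Write $P=(P',P'')$. The $P'$-component of $\partial_h\Psi(y_0,0)$ is multiplication by $q_{a_0}^L\delta(u_0)\in\mathcal H$. This function has no zeros on $\Gamma$. If it has $\nu$ zeros in $\Delta$, its multiples form a complement in $\mathcal H$ to the polynomials of degree less than $\nu$.

Let $\mathcal Q$ be the slice on which $P'-P_0'$ is a polynomial of degree less than $\nu$. By the inverse function theorem, $\Psi$ is a local biholomorphism from $\mathcal Q\times\mathcal H^n$ to the space of all pairs $(a,P)$.

The restriction $\Phi|_{\mathcal Q}$ is Fredholm, because $\partial\Phi/\partial P''$ is a square matrix over $\mathcal H$ that is invertible on $\Gamma$. So near $y_0$, the set $\mathcal Y=\mathcal A\cap\mathcal Q$ is a finite-dimensional analytic set. Putting $\mathcal Y^\circ=\mathcal Y\cap\mathcal A^\circ$, we have locally
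$$(\mathcal A,\mathcal A^\circ)\cong(\mathcal Y,\mathcal Y^\circ)\times\mathcal O,$$
where $\mathcal O$ is a ball in $\mathcal H^n$. The set $\mathcal Y^\circ$ is a manifold, being a holomorphic retract of one. Its complement in $\mathcal Y$ is analytic.

**The index.** Let $S'\subset\mathcal Y$ be a complex submanifold of dimension $l$, and let $S=\Psi(S'\times\mathcal O)$. If the chart is small, the projection $P':S\to\mathcal H^n$ is Fredholm of complex index $l-n\nu$.

Form a bundle $\mathcal E_u$ on $\mathbb P^1$ by gluing $u^*TU$ over $\Sigma$ to the trivial bundle over $\Delta$, using $q_a\,dz'$ on $\Gamma$. At fixed $a$, a variation $\xi$ over $\Sigma$ matches a variation $\dot P$ exactly when $q_a\,dz'(\xi)=\dot P'$ on $\Gamma$. Varying $a$ adds a finite-rank term to this condition. If $\dot P'$ ranged freely over $\mathcal H^n$, we would obtain a Cauchy–Riemann operator on $\mathcal E_u$. Hence the problem on $\mathcal B(S)$ is Fredholm, of real index
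$$2n+2\deg\mathcal E_u+2(l-n\nu).\tag{$*$}$$
This includes the case where $S'$ is open in $\mathcal Y^\circ$. The integer $\deg\mathcal E_u$ is unchanged by $C^0$-small changes of $(a,u|_\Sigma)$.

**The strata.** Let $\mathcal Y_l$ be the union of the $l$-dimensional irreducible components of $\mathcal Y$ that meet $\mathcal Y^\circ$. Then $\mathcal Y_l\setminus\mathcal Y^\circ$ is a countable union of complex manifolds $S'$ of dimension less than $l$. Take all the corresponding $S$. By separability, countably many charts cover all the points $y_0$ under consideration.

Given a convergent sequence as in the statement, work in a chart containing the limit. Along a subsequence, the $\mathcal Y$-coordinates lie in a single $\mathcal Y_l\cap\mathcal Y^\circ$. Their limit lies in $\mathcal Y_l\setminus\mathcal Y^\circ$, and $(*)$ gives the inequality. ∎

Call the pair with $a=0$ and $u\equiv x$ the *vertex*.

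**Lemma 6.** Let $\mathbf J_j\to\mathbf J$ be admissible. Let $(a_j,u_j)\in\mathcal M(\mathbf J_j)$, with $a_j$ converging to an allowed value $a$. Then a subsequence converges to one of the following:

- an element of $\mathcal M(\mathbf J)$;
- the vertex, which cannot occur in (III);
- a nonconstant solution over a stratum, where the expected dimension is smaller by at least two.

*Proof.* Apply Lemma 3(b) on $\mathbb P^1\setminus\{\pm a\}$ at $w_0=\infty$. No plane occurs, since $J_\infty=J$. The functions $P_j=q_{a_j}u_j$ converge smoothly near $\Gamma$, and hence in $\mathcal H^N$.

A constant limit equals $x$. If it had $a\ne0$, Lemma 1(b) would give $x\in U_{1,d}$, contrary to the choice of $x$. The remaining limits are full or are covered by Lemma 5. ∎

### 5.3 Transversality

Fix a prime $p>\max(d,\mu)$ and put $G=\mathbb Z/p$. In (I) and (II), $G$ rotates $w$ and $a$. In (III), it rotates
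$$\zeta=\frac{w-a}{w+a},$$
and we take $\Delta$ invariant.

No nonconstant solution is $G$-invariant. Indeed, a free orbit of poles would contribute at least $p>d$ to the total order, and a pole at a fixed point would have order divisible by $p$.

**Lemma 7.** Let $O\subset(\mathbb C\setminus\Delta)\times\{\rho<\rho_0\}$ be open. After a generic small perturbation of $\mathbf J$ vanishing outside $O$, all nonconstant solutions with $u(\infty)=x$ whose graphs meet $O$ are regular. This holds over $\mathcal A^\circ$ and over every stratum, and likewise for paths of families. If $\mathbf J$ and $O$ are $G$-invariant, the perturbation can be taken $G$-invariant.

*Proof.* We follow [MS, §3.2], using Floer's Banach space of smooth perturbations. A cokernel element of the universal linearization consists of an $L^{4/3}$ form $\eta$ on $\Sigma$ and a multiplier for the constraint. The form solves the adjoint equation in $\operatorname{int}\Sigma$, away from the support of the constraint.

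Varying $\mathbf J$ near $(w,u(w))\in O$ forces $\eta(w)=0$ wherever $du(w)\ne0$. For invariant variations we also require $u(\gamma w)\ne u(w)$ for all $\gamma\in G\setminus\{1\}$. By unique continuation these conditions hold on a dense open set, since $u$ is neither constant nor invariant. So $\eta$ vanishes on an open set, and hence everywhere. The multiplier then vanishes too.

Now apply the Sard–Smale theorem to the countably many problems. ∎

## 6. Proof of Theorem 2

### Step 1: a congruence in settings (I) and (II)

Start with an admissible family that depends only on $|w|$ and equals $J_0$ on $B$. Perturb it $G$-invariantly by Lemma 7, with
$$O=(\mathbb C\setminus\Delta)\times(\{\rho<\rho_0\}\setminus B).$$
Call the result $\mathbf J$. A nonconstant solution through $x$ whose graph misses $O$ is $J_0$-holomorphic. By the choice of $x$, it is full and regular. Thus $\mathcal M=\mathcal M(\mathbf J)$ is an oriented $2m$-manifold, and $G$ preserves its orientation.

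Let $\overline{\mathcal M}$ be the set of all limits in Lemma 6, over all sequences $\mathbf J_j\to\mathbf J$. It is compact in (I), and proper over $\{|a|<1/4\}$ in (II). Its closed subset $\partial\mathcal M=\overline{\mathcal M}\setminus\mathcal M$ is covered by countably many manifolds of dimension at most $2m-2$. This includes the vertex, since $m\ge1$.

Taking principal parts defines a continuous equivariant map
$$\Pi:\overline{\mathcal M}\to W,\qquad (a,u)\mapsto(a,P\bmod q_a).$$
It is smooth on $\mathcal M$ and on the manifolds covering $\partial\mathcal M$. Only the vertex maps to $0$. The action of $G$ on $W\setminus\{0\}$ is free, because its weights lie between $1$ and $d$.

Solutions near the vertex map $\Sigma$ into $B$, so they are $J_0$-holomorphic. Conversely, small elements of $Z$ map $\Sigma$ into $B$, so they are solutions. Hence $\Pi$ identifies a neighbourhood of the vertex with a neighbourhood of $0$ in $Z$.

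The map $\varphi=g\circ\Pi$ is proper, with target $\mathbb C^m$ in (I) and $\{|a|<1/4\}$ in (II). A generic path in the target misses $\varphi(\partial\mathcal M)$. So the signed count of preimages of a generic value is a well-defined integer $\deg\varphi$. We claim that
$$\deg\varphi\equiv\mu\pmod p.\tag{1}$$

The vertex is an isolated zero of $\varphi$, so the other zeros form a compact set $K$. Choose finitely many smooth equivariant maps $\psi_i:W\to\mathbb C^m$, compactly supported in $\{|a|<1/8\}\setminus\{0\}$, whose values span $\mathbb C^m$ over $\mathbb R$ at every point of $\Pi(K)$. This is possible because the action is free there.

For small generic $t$, put $\varphi_t=\varphi+\sum t_i\,\psi_i\circ\Pi$. It has the same degree as $\varphi$, as one sees by counting over a value near the end of the target. By Sard's theorem, its zeros other than the vertex are finitely many regular points of $\mathcal M$. They form free $G$-orbits, with the sign constant on each orbit.

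A small generic value of $\varphi_t$ therefore has $\mu$ positive preimages near the vertex, and its other preimages have signed count divisible by $p$. This proves (1).

**If $k=1$**, then $\overline{\mathcal M}$ is compact, so $\varphi$ is bounded and $\deg\varphi=0$. This contradicts (1), since $0<\mu<p$.

### Step 2: fixing the poles

From now on $k=2$, so $\varphi=a$. Fix a regular value $a\ne0$ outside $\varphi(\partial\mathcal M)$. Pass to setting (III), with
$$\Delta=\{\,|\log|\zeta||\ge\tau+1\,\},$$
where $\tau$ is large and is chosen in Step 3.

By Lemmas 6 and 7, a generic admissible family in (III) has a finite moduli space. Its signed count $\mathcal N$ does not depend on the family. Indeed, along a generic path the possible degenerate limits have expected dimension at most $-1$, so they do not occur.

Perturb the family from Step 1 slightly over $1<|w|<\infty$, making it generic for (III). It remains admissible for (II). By Lemma 6 and the choice of $a$, the signed count over $a$ is unchanged. Therefore
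$$\mathcal N=\deg\varphi\equiv\mu\pmod p.\tag{2}$$

### Step 3: rotating about the poles

Let $C$ be the circle $|\zeta|=1$, which contains $w=\infty$. Identify $B$ with the closed unit ball, with $x=0$.

Choose an admissible family that depends only on $|\zeta|$ and equals $J$ for $|\log|\zeta||\le\tau$. If $\tau$ is large, the following holds for all sufficiently small perturbations of this family:

> Every solution of area at most $E$ with $u(C)\subset B$ has $\operatorname{diam}u(C)<1/2$.

Otherwise, let $\tau\to\infty$ and let the perturbations tend to zero. Lemma 3(b) then produces a $J$-curve meeting $B$, contrary to Lemma 4.

Among maps with $u(C)\subset\operatorname{int}B$, replace the constraint $u(\infty)=x$ by
$$(1-s)\,u(\infty)+\frac{s}{2\pi}\int_C u\,d\arg\zeta=0,\qquad s\in[0,1].\tag{3}$$
This puts $0$ in the convex hull of $u(C)$. So every solution has $u(C)\subset\frac12B$, and no sequence of solutions escapes the open condition. At $s=0$ we recover the whole original moduli space: for large $\tau$, Lemma 3(b) shows in the same way that $u(\infty)=x$ forces $u(C)\subset\frac12B$.

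Take a small generic $G$-invariant perturbation, with
$$O=(\operatorname{int}\Sigma\setminus G\cdot\infty)\times\{\rho<\rho_0\}.$$
The proof of Lemma 7 applies to (3), both with $s$ variable and at $s=0,1$. The only change is that $\eta$ solves the adjoint equation off $C$. The graph meets $O$ on both sides of $C$, so again $\eta=0$.

The proof of Lemma 6 also applies. No plane forms at $\infty$, by Lemma 4. A constant limit would equal $x$ by (3), and is excluded by Lemma 1(b). Limits over the strata have negative expected dimension.

Thus the full solutions of log degree $e=0$ satisfying (3) form a compact oriented one-dimensional cobordism. Its end at $s=0$ has signed count $\mathcal N$. At $s=1$ the constraint is $G$-invariant, so $G$ acts freely on the solutions and preserves their signs. Hence $p$ divides $\mathcal N$. This contradicts (2) and proves Theorem 2. ∎

## 7. Proofs of the main results

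**Proof of Theorem B.** We may take $k$ minimal. A large sublevel set of $\rho$, with the form $\lambda$, is Liouville deformation equivalent to $\overline U$ [M, Appendix]. After rescaling $\theta$ and using the Liouville flow, we may therefore assume that the given domain $(M,\theta)$ lies in $U$, with $\lambda|_M-\theta$ exact.

Let $J$ be convex on $M$ and integrable near an interior point $y$. Extend it to a compatible structure on $U$ that equals $J_0$ outside a compact set. Choose a compactly supported Hamiltonian diffeomorphism $\psi$ such that $\psi(x)=y$ and $\psi^*J=J_0$ at $x$.

By integrability, there is a germ of biholomorphism from $J_0$ to $\psi^*J$ that fixes $x$ and has derivative the identity there. Cutting it off in a small ball gives a diffeomorphism $\chi$ that is arbitrarily $C^1$-close to the identity. Then $(\psi\chi)^*J$ is tame and equals $J_0$ near $x$.

Apply Theorem 2 to this structure. By removal of singularities, the resulting curve extends to a sphere in $X$. Composing with $\psi\chi$ preserves its homology class, and so its area. We obtain a proper $J$-holomorphic map $v:S\to U$ through $y$, of area at most $E$, where $S$ is $\mathbb P^1$ minus at most $k$ points.

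Since $M$ is exactly embedded and $J$ is convex on it, the map $H_1(v^{-1}(\operatorname{int}M))\to H_1(S)$ is injective [M, Lemma 2.3]. A component of $v^{-1}(\operatorname{int}M)$ whose image contains $y$ is the required curve. ∎

**Proof of Theorem A.** By Theorem C, $U$ is 1-uniruled in case (1) and 2-uniruled in case (2). By Theorem B and (M1), so is $V$. Now apply (M2). ∎

**Proof of Corollary D.** The completion of $(\mathbb C^*)^n$ is $T^*T^n$. So a Weinstein neighbourhood of an exact torus, expanded by the Liouville flow, gives $(\mathbb C^*)^n\preceq U$. Since $\bar\kappa((\mathbb C^*)^n)=0$, the first statement follows from Theorem A(1).

Suppose $\sum\alpha_i>\alpha$, and let $f(y)=1$. Put
$$u_i(\zeta)=y_i+\sum_{j=1}^{\alpha_i}c_{ij}\zeta^j.$$
The identity $f(u)=1$ amounts to $\alpha$ equations in $\sum\alpha_i$ unknowns. They have the solution $c=0$, and hence a nonzero solution. So $\{f=1\}$ is 1-uniruled and contains no exact torus.

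Suppose $\sum\alpha_i\le\alpha$, and consider
$$Y_{s,t}=\{f+s\,z_0\cdots z_n=t\}.$$
Restrict to parameters for which $t$ is a regular value and the part $f_s$ of weight $\alpha$ of the left side has an isolated critical point. These form a connected Zariski open set containing $(0,1)$.

Take a common multiple $L$ of the weights, larger than each of them, and put
$$\phi=\sum_i\left(\alpha_i|z_i|^{2L/\alpha_i}+|z_i|^2\right).$$
The critical points of $\phi|_{Y_{s,t}}$ are bounded, locally uniformly in $(s,t)$. Otherwise, weighted rescaling would give a critical point of $\sum\alpha_i|z_i|^{2L/\alpha_i}$ on the smooth variety $\{f_s=0\}\setminus\{0\}$. The weighted Euler vector field rules this out.

So large sublevel sets of $\phi$ in the $Y_{s,t}$ are Liouville deformation equivalent. Their completions agree with that of the Milnor fibre, since the completion does not depend on the exhausting strictly plurisubharmonic function [EG].

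On the torus $T=\{|z_i|=1,\ z_0\cdots z_n=1\}$ we have
$$-d\phi\circ J_0=(2L+2)\sum_i d\arg z_i=0.$$
Thus $T$ is an exact Lagrangian in $\{z_0\cdots z_n=1\}$. Take $|s|$ large and $t/s$ close to $1$. Near $T$, the hypersurface $Y_{s,t}$ is then a $C^\infty$-small perturbation of $\{z_0\cdots z_n=1\}$. Moser's argument, applied to the two Liouville forms near $T$, carries $T$ to an exact Lagrangian torus in $Y_{s,t}$. ∎
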